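# Simple and stable modules for multiplicative preprojective algebras of arbitrary quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crawley-Boevey and Hubery proved that certain "nearly representations" of affine deformed preprojective algebras are never simple. This is the last step in classifying the dimension vectors of simple modules for deformed preprojective algebras. We prove the corresponding classification for multiplicative preprojective algebras, for every quiver, every stability condition and every algebraically closed field. We also determine when a multiplicative quiver variety is non-empty, and prove that it is then irreducible. One consequence is a sharp theorem on nearly representations, which implies the theorem of Crawley-Boevey and Hubery. Another is the solution of the Deligne–Simpson problem in every characteristic.

## 1. Introduction

### 1.1 Setting

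Let $K$ be an algebraically closed field. Let $Q$ be a finite quiver with vertex set $I$; loops and multiple arrows are allowed. Write $ha$ and $ta$ for the head and tail of an arrow $a$. Fix a total order on the arrows of the double $\bar Q$. All representations are finite-dimensional.

If $X$ is a representation of $\bar Q$ with every $1+X_aX_{a^*}$ invertible, put
$$\Phi_i(X)=\prod_{a\in\bar Q,\ ha=i}(1+X_aX_{a^*})^{\pm1},$$
with exponent $+1$ for $a\in Q$ and $-1$ otherwise. Then $\prod_i\det\Phi_i(X)=1$. For $q\in(K^*)^I$, the modules for the *multiplicative preprojective algebra* $\Lambda^q=\Lambda^q(Q)$ of [CS] are the $X$ with $\Phi_i(X)=q_i$ for all $i$. They satisfy $q^{\underline\dim X}=1$, where $q^\alpha=\prod_i q_i^{\alpha_i}$.

Let $\theta\in\mathbb Q^I$. A module $X$ is *semistable* if $\theta\cdot\underline\dim X=0$ and $\theta\cdot\underline\dim U\le0$ for all submodules $U$. It is *stable* if moreover $X\neq0$ and the inequality is strict for $0\ne U\ne X$. For $\theta=0$, stable means simple.

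Write $\mathrm{Rep}^{s}(\alpha)\subseteq\mathrm{Rep}^{ss}(\alpha)\subseteq\mathrm{Rep}(\alpha)$ for the varieties of stable, semistable and all module structures on $\bigoplus_i K^{\alpha_i}$. The *multiplicative quiver variety* $\mathcal M(\alpha)$ is King's quotient [Ki] of $\mathrm{Rep}^{ss}(\alpha)$ by $G_\alpha=\prod_i \mathrm{GL}_{\alpha_i}$. Its points are the isomorphism classes of direct sums of stable modules of total dimension $\alpha$.

Put
$$e(\alpha)=\sum_{a\in Q}\alpha_{ha}\alpha_{ta},\qquad T(\alpha)=\alpha\cdot\alpha-e(\alpha),\qquad p(\alpha)=1-T(\alpha),$$
and let $(-,-)$ be the symmetric bilinear form with $(\alpha,\alpha)=2T(\alpha)$. Define
$$L=\{\beta\in\mathbb Z^I: q^\beta=1,\ \theta\cdot\beta=0\},\qquad R=\{\text{positive roots of $Q$ lying in }L\}.$$

A *decomposition* of $\alpha$ is an unordered expression $\alpha=\beta_1+\dots+\beta_r$ with $r\ge1$ and all $\beta_j\in R$. It is *trivial* if $r=1$. When decompositions exist, let $P(\alpha)$ be the largest value of $\sum_j p(\beta_j)$. Call a decomposition *maximal* if it attains this value, and let $c(\alpha)$ be the number of maximal decompositions. Finally,
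$$\Sigma=\Sigma_{q,\theta}=\Big\{\alpha\in R:\ p(\alpha)>\sum_j p(\beta_j)\text{ for every non-trivial decomposition of }\alpha\Big\}.$$

### 1.2 Previous results

For the deformed preprojective algebra $\Pi^\lambda Q$, the dimension vectors of simple modules were determined in [CB01]. The main theorem of [CH18] isolates the hardest step. Let $Q$ be affine with minimal imaginary root $\delta$, and let $\lambda\cdot\delta=0$. Suppose a representation of $\bar Q$ of dimension $m\delta$, $m>1$, satisfies the relations of $\Pi^\lambda Q$ up to an error of rank at most one at an extending vertex. Then it is not simple.

For $\Lambda^q$, the best results I know of are the following.

* **Existence.** Crawley-Boevey and Shaw [CS] settled the case of real roots with $\theta=0$, over any field. Using [CB04], they proved existence in the Deligne–Simpson problem, which concerns star-shaped quivers over $\mathbb C$. For general quivers their criterion assumes characteristic zero and assumes that $\mathrm{Rep}(\alpha)\neq\emptyset$.
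* **Necessity.** Over $\mathbb C$ and for $\theta=0$, Crawley-Boevey and Hubery [CH25, Theorem 7.5] proved that simple modules have dimension vector in $\Sigma$. Shu [Sh25] and Hennecart [He] gave other proofs for the Deligne–Simpson problem.
* **Irreducibility.** Shu [Sh26] proved that tame character varieties over $\mathbb C$ are irreducible, extending the generic case of [HLRV]. These varieties correspond to comet-shaped quivers. A few other special quivers are discussed in [Sh26, §1].
* **Point counts.** Tame character varieties and stacks were counted in [HLRV] for generic parameters, and by Scognamiglio [Sc] for non-generic ones. An extension to all quivers is conjectured in [Sc, §6.7].

Schedler and Tirelli [ST, §1.3 and §7] posed the general problems of non-emptiness, connectedness and the dimension vectors of stable modules. The last two are still described as open over $\mathbb C$ in [Sh26, §1.3] and [He, §5].

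### 1.3 New results

**Theorem A.** *Let $K$ be algebraically closed of any characteristic. Let $Q,q,\theta$ be arbitrary and let $0\neq\alpha\in\mathbb N^I$.*

1. *$\mathrm{Rep}^{ss}(\alpha)$ is non-empty if and only if $\alpha$ has a decomposition. It then has dimension $e(\alpha)+P(\alpha)$, and exactly $c(\alpha)$ irreducible components of that dimension.*
2. *There is a stable $\Lambda^q$-module of dimension $\alpha$ if and only if $\alpha\in\Sigma_{q,\theta}$. In that case $\mathrm{Rep}^{ss}(\alpha)$ is irreducible.*
3. *If $\mathcal M(\alpha)$ is non-empty, it is irreducible of dimension $2P(\alpha)$.*

Fix a vertex $v$. Following [CH18], a *nearly representation* of $\Lambda^q$ is a representation $X$ of $\bar Q$ with all $1+X_aX_{a^*}$ invertible, such that
$$q^{\underline\dim X}=1,\qquad \Phi_i(X)=q_i\ \ (i\ne v),\qquad \operatorname{rank}(\Phi_v(X)-q_v)\le1 .$$

**Theorem B.** *Let $Q$ be affine, let $v$ be any vertex, and let $m\ge1$ satisfy $q^{m\delta}=1$.*

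1. *Suppose $\delta_v=1$, $q^\delta=1$ and $m>1$. Then every nearly representation of dimension $m\delta$ has a filtration whose $m$ subquotients are $\Lambda^q$-modules of dimension $\delta$. In particular it is not simple.*
2. *In every other case there is a simple nearly representation of dimension $m\delta$.*

Over $\mathbb C$, the non-simplicity in (1) also follows from [CH25]. In §10 we show that Theorem B implies the main theorem of [CH18] in every characteristic. We also solve the Deligne–Simpson problem over every algebraically closed field (Corollary C).

The starting point is a count of $\mathrm{Rep}^{ss}(\alpha)$ over finite fields, valid for every quiver. It uses the character-theoretic method of [HLRV] and [Sc], together with a computation for a single arrow (Lemma 3.2). We then prove non-existence of stable modules by showing that non-stable modules already account for all the components, or for too many of the points.

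## 2. Preliminaries

Let $\epsilon_i$ be the coordinate vectors. The Weyl group $W$ is generated by the reflections $s_i\alpha=\alpha-(\alpha,\epsilon_i)\epsilon_i$ at loop-free vertices. The fundamental region $\mathcal F$ consists of the non-zero $\alpha\in\mathbb N^I$ with connected support and $(\alpha,\epsilon_i)\le0$ for all $i$. We use the following standard facts [Ka].

* Roots have connected support, and $s_i$ permutes the positive roots other than $\epsilon_i$.
* Real roots have $p=0$, and their reflections lie in $W$.
* The positive imaginary roots form the set $W\mathcal F$ and have $p\ge1$. A non-zero vector of $\mathbb N^I$ proportional to an imaginary root is an imaginary root.
* A root is *isotropic* if $T=0$. An isotropic root in $\mathcal F$ has affine support, where the one-loop quiver counts as affine.
* For an affine quiver, $T$ is positive semidefinite with radical $\mathbb Z\delta$, and the roots are the non-zero vectors with $T\le1$.

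**Lemma 2.1** (Kac). *Let $\alpha\in\mathcal F$ be a sum of non-zero vectors $\gamma_1,\dots,\gamma_r\in\mathbb N^I$, with $r\ge2$. Then $T(\alpha)\le\sum_k T(\gamma_k)$. Equality holds if and only if $T(\alpha)=0$ and every $\gamma_k$ is proportional to $\alpha$.*

*Proof.* For $0<\gamma<\alpha$, let $b_i\in[0,1]$ be the ratio of the $i$th coordinates of $\gamma$ and $\alpha$, for $i$ in the support of $\alpha$. Then
$$(\gamma,\alpha-\gamma)=\sum_i b_i(1-b_i)\alpha_i(\alpha,\epsilon_i)+\tfrac12\sum_{i\ne j}(\epsilon_i,\epsilon_j)\alpha_i\alpha_j(b_i-b_j)^2\le0 .$$
Equality forces $b_i$ to be constant, by connectedness, and then $T(\alpha)=0$. Now use $2T(\alpha)-2\sum_k T(\gamma_k)=\sum_k(\gamma_k,\alpha-\gamma_k)$. ∎

We use three results of Crawley-Boevey and Shaw [CS, Theorems 1.6, 1.7 and 1.10].

**(F1)** Over any field,
$$\dim\mathrm{Ext}^1(X,Y)=\dim\mathrm{Hom}(X,Y)+\dim\mathrm{Hom}(Y,X)-(\underline\dim X,\underline\dim Y).$$

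**(F2)** Over any field, let $i$ be loop-free with $q_i\neq1$, and define $q'$ by $q'^{\,\gamma}=q^{s_i\gamma}$. There is an equivalence from $\Lambda^q$-modules to $\Lambda^{q'}$-modules which acts as $s_i$ on dimension vectors.

**(F3)** Over an algebraically closed field, every component of $\mathrm{Rep}(\alpha)$ has dimension at least $e(\alpha)+p(\alpha)$. The open set where $\mathrm{End}(X)=K$ is empty or smooth of exactly that dimension. In particular this holds for $\mathrm{Rep}^s(\alpha)$.

The semistable modules form an abelian length category $\mathcal A$, closed under extensions. Its simple objects are the stable modules.

Over a finite field $\mathbb F_u$, put $\mathrm{wt}(X)=u^{T(\underline\dim X)}/|\mathrm{Aut}\,X|$. Sums over modules are taken over isomorphism classes. Let $g^X_{X'X''}$ be the number of submodules $U\subseteq X$ with $U\cong X'$ and $X/U\cong X''$. Riedtmann's formula [Ri] gives
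$$\sum_X\frac{g^X_{X'X''}}{|\mathrm{Aut}\,X|}=\frac{|\mathrm{Ext}^1(X'',X')|}{|\mathrm{Hom}(X'',X')|\,|\mathrm{Aut}\,X'|\,|\mathrm{Aut}\,X''|}.$$
By (F1) this becomes
$$\sum_X g^X_{X'X''}\,\mathrm{wt}(X)=|\mathrm{Hom}(X',X'')|\ \mathrm{wt}(X')\,\mathrm{wt}(X''). \tag{2.1}$$

## 3. Counting points

Put $z=u^{-1/2}$. For partitions $\lambda,\mu,\eta$, define in terms of skew Schur functions
$$[\lambda/\eta]=s_{\lambda/\eta}(z,z^3,z^5,\dots),\qquad[\lambda]=[\lambda/\emptyset],\qquad H_{\lambda\mu}=\sum_{\eta\subseteq\lambda\cap\mu}[\lambda/\eta]\,[\mu/\eta].$$
These are rational functions of $z$, and $[\lambda/\eta]$ has the parity of $|\lambda|-|\eta|$. Let $k_i$ be the valency of $i$, with loops counted twice. Summing over $I$-tuples of partitions, set
$$\Omega(u,x)=\sum_{(\lambda^i)}\ \prod_{i\in I}[\lambda^i]^{2-k_i}x_i^{|\lambda^i|}\ \prod_{a\in Q}H_{\lambda^{ha}\lambda^{ta}} .$$
Each term is even in $z$. So the coefficients lie in $\mathbb Q(u)$, and they have no poles for real $u>1$. Define $B_\beta\in\mathbb Q(u)$, for $0\ne\beta\in\mathbb N^I$, by
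$$\log\Omega(u,x)=\sum_{n\ge1}\sum_\beta\frac{B_\beta(u^n)}{n(u^n-1)}\,x^{n\beta}. \tag{3.1}$$
These functions depend only on $Q$.

**Theorem 3.1.** *For every prime power $u$, every $q\in(\mathbb F_u^*)^I$ and every $\theta$,*
$$\sum_{\alpha}u^{T(\alpha)}\frac{|\mathrm{Rep}^{ss}(\alpha)(\mathbb F_u)|}{|G_\alpha(\mathbb F_u)|}\,x^\alpha=\exp\Big(\sum_{n\ge1}\ \sum_{0\neq\beta\in L\cap\mathbb N^I}\frac{B_\beta(u^n)}{n}\,x^{n\beta}\Big).$$

We recall Green's description of the characters of $G_n=\mathrm{GL}_n(\mathbb F_u)$; see [Ma, Chapter IV]. Let $\Theta$ be the union, over $d\ge1$, of the sets of Frobenius orbits of size exactly $d$ on the characters of $\mathbb F_{u^d}^*$. For $\varphi\in\Theta$, let $d_\varphi$ be its size, and let $\omega_\varphi$ be the common restriction of its members to $\mathbb F_u^*$.

* The irreducible characters $\chi^{\boldsymbol\lambda}$ of $G_n$ are indexed by the partition-valued functions $\boldsymbol\lambda$ on $\Theta$ with $\sum_\varphi d_\varphi|\boldsymbol\lambda(\varphi)|=n$.
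* The map $\chi^{\boldsymbol\lambda}\mapsto\bigotimes_\varphi s_{\boldsymbol\lambda(\varphi)}$ turns parabolic induction into multiplication of symmetric functions.
* The central character of $\chi^{\boldsymbol\lambda}$ is $\prod_\varphi\omega_\varphi^{|\boldsymbol\lambda(\varphi)|}$.
* For a class function $f$ on $G_n$, put $D(f)=u^{n^2/2}f(1)/|G_n|$. The degree formula [Ma, IV (6.7)] and the hook formula for $s_\lambda(1,t,t^2,\dots)$ give $D(\chi^{\boldsymbol\lambda})=\prod_\varphi[\boldsymbol\lambda(\varphi)](z^{d_\varphi})$.

By adjunction, the parabolic restriction of $\chi^{\boldsymbol\lambda}$ to $G_r\times G_{n-r}$ is $\sum_{\boldsymbol\eta}\chi^{\boldsymbol\eta}\otimes\chi^{\boldsymbol\lambda/\boldsymbol\eta}$, for either choice of parabolic subgroup. Here $\chi^{\boldsymbol\lambda/\boldsymbol\eta}$ corresponds to $\bigotimes_\varphi s_{\boldsymbol\lambda(\varphi)/\boldsymbol\eta(\varphi)}$. By linearity, $D(\chi^{\boldsymbol\lambda/\boldsymbol\eta})=\prod_\varphi[\boldsymbol\lambda(\varphi)/\boldsymbol\eta(\varphi)](z^{d_\varphi})$.

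**Lemma 3.2.** *Let $\chi^{\boldsymbol\lambda}$ and $\chi^{\boldsymbol\mu}$ be irreducible characters of $G_n$ and $G_m$. Summing over $n\times m$ matrices $A$ and $m\times n$ matrices $A'$ with $1+AA'$ invertible,*
$$\frac1{|G_n||G_m|}\sum_{A,A'}\overline{\chi^{\boldsymbol\lambda}(1+AA')}\,\chi^{\boldsymbol\mu}(1+A'A)=u^{-(n-m)^2/2}\prod_\varphi H_{\boldsymbol\lambda(\varphi)\boldsymbol\mu(\varphi)}(z^{d_\varphi}).$$

*Proof.* The sum over $A'$ depends only on the rank $r$ of $A$. The number of matrices of rank $r$ is
$$\frac{|G_n||G_m|}{|G_r||G_{n-r}||G_{m-r}|\,u^{r(n-r)+r(m-r)}} .$$
Take $A=\begin{pmatrix}1_r&0\\0&0\end{pmatrix}$ and $A'=\begin{pmatrix}g-1&b\\b'&b''\end{pmatrix}$. Then
$$1+AA'=\begin{pmatrix}g&b\\0&1\end{pmatrix},\qquad 1+A'A=\begin{pmatrix}g&0\\b'&1\end{pmatrix},$$
and invertibility means $g\in G_r$.

The sums over $b$ and $b'$ give the two parabolic restrictions evaluated at $(g,1)$, multiplied by $u^{r(n-r)}$ and $u^{r(m-r)}$. The sum over $b''$ gives $u^{(n-r)(m-r)}$. Now sum over $g$ and use orthogonality of characters. The left side of the lemma becomes
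$$\sum_r u^{(n-r)(m-r)}\sum_{\chi^{\boldsymbol\eta}\in\mathrm{Irr}\,G_r}\frac{\chi^{\boldsymbol\lambda/\boldsymbol\eta}(1)}{|G_{n-r}|}\,\frac{\chi^{\boldsymbol\mu/\boldsymbol\eta}(1)}{|G_{m-r}|}=u^{-(n-m)^2/2}\sum_{\boldsymbol\eta}D(\chi^{\boldsymbol\lambda/\boldsymbol\eta})\,D(\chi^{\boldsymbol\mu/\boldsymbol\eta}).$$
The last sum factorises over $\varphi$ as claimed. ∎

*Proof of Theorem 3.1.* First let $\theta=0$. The left side is then $N=\sum_X\mathrm{wt}(X)x^{\underline\dim X}$.

Fix $\alpha$. For $a\in Q$, let $f_a(g,g')$ be the number of pairs $(X_a,X_{a^*})$ with $1+X_aX_{a^*}=g$ and $(1+X_{a^*}X_a)^{-1}=g'$. This is a class function on $G_{\alpha_{ha}}\times G_{\alpha_{ta}}$, even when $a$ is a loop. Lemma 3.2 gives its coefficient on $\chi^{\boldsymbol\lambda}\otimes\chi^{\boldsymbol\mu}$.

The number $|\mathrm{Rep}(\alpha)(\mathbb F_u)|$ is the sum of $\prod_af_a(g_a,g'_a)$ over all choices for which the ordered product of the $k_i$ group elements at each vertex $i$ equals $q_i$. For irreducible characters $\chi_1,\dots,\chi_k$ of $G=G_{\alpha_i}$, with $k=k_i$, the sum
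$$\frac1{|G|}\sum_{g_1\cdots g_k=q_i}\chi_1(g_1)\cdots\chi_k(g_k)$$
vanishes unless all $\chi_j$ equal a single $\chi$. In that case it is
$$\Big(\frac{\chi(1)}{|G|}\Big)^{2-k}\omega_\chi(q_i)=u^{(k-2)\alpha_i^2/2}D(\chi)^{2-k}\omega_\chi(q_i),$$
where $\omega_\chi$ is the central character. When $k=0$, the vertex contributes the sum of this expression over all $\chi$, by the decomposition of the regular character.

The exponents of $u$ from the vertices and the arrows add up to
$$\sum_i\tfrac12(k_i-2)\alpha_i^2-\sum_{a\in Q}\tfrac12(\alpha_{ha}-\alpha_{ta})^2=-T(\alpha).$$
Everything else factorises over $\Theta$, so
$$N=\prod_{\varphi\in\Theta}\Omega\big(u^{d_\varphi},\,(\omega_\varphi(q_i)x_i^{d_\varphi})_i\big).$$
By (3.1),
$$\log N=\sum_{n,\beta}\frac{B_\beta(u^n)}{n(u^n-1)}\,x^{n\beta}\sum_{\varphi:\ d_\varphi\mid n}d_\varphi\,\omega_\varphi(q^\beta)^{n/d_\varphi}.$$
Every character of $\mathbb F_{u^n}^*$ is uniquely the composite of a norm map with a member of some $\varphi$ with $d_\varphi\mid n$. So the inner sum is the sum of all characters of $\mathbb F_{u^n}^*$ evaluated at $q^\beta$. It equals $u^n-1$ if $q^\beta=1$, and $0$ otherwise. This proves the case $\theta=0$.

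For general $\theta$, use Harder–Narasimhan filtrations for the slope $\theta\cdot\underline\dim X/\dim X$. By their uniqueness and Galois descent, a module over $\mathbb F_u$ is semistable if and only if it is semistable over $\overline{\mathbb F}_u$.

Let $N_+,N_0,N_-$ be the parts of $N$ given by the modules whose Harder–Narasimhan slopes are all positive, all zero, and all negative. Each module has a unique three-step filtration with subquotients of these types, in this order. There are no non-zero maps from an earlier subquotient to a later one. Hence (2.1) gives $N=N_+N_0N_-$.

The logarithms of the three factors involve only monomials $x^\alpha$ with $\theta\cdot\alpha>0$, $=0$ and $<0$ respectively. So $\log N_0$ is the part of $\log N$ with $\theta\cdot\alpha=0$. ∎

## 4. The leading term

**Proposition 4.1.** *If $\beta$ is not a root, then $B_\beta=0$. If $\beta$ is a root, then $B_\beta(u)=u^{p(\beta)}(1+O(u^{-1}))$ as $u\to\infty$.*

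*Proof.* **Support.** Since $H_{\lambda\emptyset}=[\lambda]$, setting $x_i=0$ in $\Omega$ amounts to deleting the vertex $i$. Also $\Omega$ is multiplicative over connected components. Hence $B_\beta=0$ if $\beta$ has disconnected support.

For a single loop-free vertex, the Cauchy identity gives
$$\sum_\lambda[\lambda]^2x^{|\lambda|}=\exp\sum_n\frac{u^nx^n}{n(u^n-1)^2}.$$
So for loop-free $i$ we have $B_{\epsilon_i}=u/(u-1)$, and $B_{m\epsilon_i}=0$ for $m>1$.

**Reflections.** Let $i$ be loop-free and $\beta\notin\mathbb N\epsilon_i$. We claim that $B_\beta=B_{s_i\beta}$, where the right side means $0$ if $s_i\beta\notin\mathbb N^I$.

Consider the finite set consisting of $\epsilon_i$, the vectors $\gamma$ with $0<\gamma<\beta$, and the vectors $s_i\gamma$ with $0<\gamma<s_i\beta$. It is disjoint from $\mathbb Z\beta$. The group $\mathbb Z^I/\mathbb Z\beta$ is the direct sum of a finite cyclic group and a free group. Reducing the free coordinates modulo distinct large primes gives a finite cyclic quotient in which no element of our set vanishes.

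For infinitely many prime powers $u$, this cyclic group embeds in $\mathbb F_u^*$. The embedding defines a parameter $q$ with $q^\beta=1$ and $q_i\neq1$. By Theorem 3.1 with $\theta=0$, the total weight of the $\Lambda^q$-modules of dimension $\beta$ is $B_\beta(u)$. Likewise, that of the $\Lambda^{q'}$-modules of dimension $s_i\beta$ is $B_{s_i\beta}(u)$. These agree by (F2), which proves the claim.

If $(\beta,\epsilon_i)>0$, then $i$ is loop-free and $s_i$ lowers $\sum_j\beta_j$. By induction on this sum, it remains to treat $\beta\in\mathcal F$.

**The fundamental region.** We compare leading terms, as is done for comet-shaped quivers in [HLRV, II]. There is a unique semistandard tableau of shape $\lambda/\eta$ with the smallest sum of entries: it has $1,2,3,\dots$ down each column. Writing $\lambda'$ for the conjugate partition,
$$[\lambda/\eta]=z^{\sum_k(\lambda'_k-\eta'_k)^2}(1+O(z^2)).$$
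In $H_{\lambda\mu}$ the unique dominant term is $\eta=\lambda\cap\mu$, so
$$H_{\lambda\mu}=z^{\sum_k(\lambda'_k-\mu'_k)^2}(1+O(z^2)).$$

For a tuple $(\lambda^i)$, define its *columns* $\gamma^k\in\mathbb N^I$ by $\gamma^k_i=(\lambda^i)'_k$. We have $\sum_i(2-k_i)\gamma_i^2+\sum_a(\gamma_{ha}-\gamma_{ta})^2=2T(\gamma)$. So the coefficient in the corresponding term of $\Omega$ is
$$u^{-\sum_kT(\gamma^k)}(1+O(u^{-1})).$$

Möbius inversion in (3.1) gives
$$\sum_\beta\frac{B_\beta(u)}{u-1}x^\beta=\sum_{d\ge1}\frac{\mu(d)}d\log\Omega(u^d,x^d).$$
Expanding the logarithms writes $B_\beta/(u-1)$ as a finite sum. Each summand is a rational multiple of $u^{-\sum_j T(\gamma_j)}(1+O(u^{-1}))$. Here $\beta=\sum_j\gamma_j$ lists the non-zero columns involved, each repeated $d$ times. The one-term list occurs exactly once, with coefficient $1$.

If $T(\beta)<0$, that summand dominates by Lemma 2.1. Thus $B_\beta/(u-1)=u^{-T(\beta)}(1+O(u^{-1}))$, as required.

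If $T(\beta)=0$, write $\beta=m\delta$ with $\delta$ indivisible. By Lemma 2.1, all summands are $O(u^{-1})$ except those in which every column is a multiple of $\delta$. Tuples whose columns are all multiples of $\delta$ correspond to ordinary partitions. Hence the limit of $B_\beta/(u-1)$ is the coefficient of $y^m$ in
$$\sum_d\frac{\mu(d)}d\log\prod_{k\ge1}(1-y^{dk})^{-1}=\sum_{k\ge1}y^k .$$
This coefficient is $1$, as required. ∎

## 5. The semistable locus

**Lemma 5.1.** *Given $K,q,\theta,\alpha$, there are a finite field $\mathbb F$ and $\bar q\in(\mathbb F^*)^I$ with the following properties.*

* *For $0\le\gamma\le\alpha$, we have $\bar q^{\,\gamma}=1$ if and only if $q^\gamma=1$.*
* *Each of $\mathrm{Rep}^{ss}(\alpha)$ and $\mathrm{Rep}^s(\alpha)$ has the same dimension and number of top-dimensional components for $(\overline{\mathbb F},\bar q)$ as for $(K,q)$. In particular, emptiness is preserved.*

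*Proof.* Let $A\subseteq K$ be the ring generated by the $q_i^{\pm1}$ and the inverses of the non-zero elements $q^\gamma-1$, for $0\le\gamma\le\alpha$. Then $\mathrm{Rep}(\alpha)$ comes from a scheme of finite type over $A$. The loci $\mathrm{Rep}^{ss}$ and $\mathrm{Rep}^s$ come from open subschemes, because Grassmannians are proper.

The dimension and number of top-dimensional components of the geometric fibres are constant over a non-empty open subset of $\operatorname{Spec}A$ [EGA, §9]. Take a closed point of this subset. Its residue field is finite. ∎

*Proof of Theorem A(1).* By Lemma 5.1 we may assume $K=\overline{\mathbb F}$. By Proposition 4.1, the right side of Theorem 3.1 is a product over $\beta\in R$.

In the factor for $\beta$, substitute $x^\beta=u^{-p(\beta)}y$. As $u\to\infty$, the factor tends coefficientwise to $\exp\sum_n y^n/n=(1-y)^{-1}$. So its coefficient of $x^{k\beta}$ is asymptotic to $u^{kp(\beta)}$.

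Thus $\mathrm{Rep}^{ss}(\alpha)$ has no points over any finite extension of $\mathbb F$ if $\alpha$ has no decomposition. Otherwise
$$|\mathrm{Rep}^{ss}(\alpha)(\mathbb F_u)|\sim c(\alpha)\,u^{e(\alpha)+P(\alpha)}.$$
The Lang–Weil estimate gives the dimension and the number of top-dimensional components. ∎

Combining this with (F3),
$$p(\alpha)\le P(\alpha)\quad\text{whenever $\alpha$ has a decomposition.} \tag{5.1}$$

Stability of a given module of dimension $\alpha$ is an open condition on $\theta\in\alpha^\perp$. So we can perturb $\theta$, keeping the module stable, until every $0\le\gamma\le\alpha$ with $\theta\cdot\gamma=0$ is proportional to $\alpha$. We call this *making $\theta$ generic*.

**Corollary 5.2.** *The dimension vector $\alpha$ of a stable module lies in $R$.*

*Proof.* Clearly $\alpha\in L$. Make $\theta$ generic. By Theorem A(1), $\alpha$ is proportional to a root $\beta$. If $\beta$ is imaginary, then $\alpha$ is a root. If $\beta$ is real, then it is indivisible, so $\alpha=k\beta$ with $k\in\mathbb N$. Now (F1) gives $2-2k^2\ge0$, so $k=1$. ∎

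## 6. Multiples of isotropic roots

**Lemma 6.1.** *Let $S$ be a simple object of $\mathcal A$ over $\mathbb F_u$, with $T(\underline\dim S)=0$ and $\mathrm{End}(S)=\mathbb F_w$. Let $X$ run over the objects of $\mathcal A$ all of whose composition factors are $S$, and let $\ell(X)$ be the length. Then*
$$\log\sum_X\frac{y^{\ell(X)}}{|\mathrm{Aut}\,X|}=\sum_{k,n\ge1}\frac{y^{kn}}{n(w^n-1)} .$$

*Proof.* Put
$$Z_r=\sum_X|\mathrm{Hom}(S^r,X)|\frac{y^{\ell(X)}}{|\mathrm{Aut}\,X|},\qquad (w)_r=\prod_{j=1}^r(1-w^j),\qquad F(\zeta)=\sum_{r\ge0}\frac{Z_r\zeta^r}{(w)_r}.$$
Let $i_k(X)$ be the number of injections $S^k\to X$. By (2.1),
$$\sum_Xi_k(X)\frac{y^{\ell(X)}}{|\mathrm{Aut}\,X|}=y^kZ_k .$$
Sorting the maps $S^r\to X$ by their kernels gives $Z_r=\sum_k\binom rk_wy^kZ_k$, with Gaussian binomial coefficients. Equivalently $F(\zeta)=E(\zeta)F(y\zeta)$, where by Euler's identity
$$E(\zeta)=\sum_r\frac{\zeta^r}{(w)_r}=\exp\sum_n\frac{\zeta^n}{n(1-w^n)}.$$

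If $h=\dim_{\mathbb F_w}\mathrm{Hom}(S,X)$, then
$$\sum_k\frac{i_k(X)}{(w)_k}=\sum_k(-1)^kw^{k(k-1)/2}\binom hk_w .$$
This equals $1$ for $X=0$, and $0$ otherwise. Hence $F(y)=1$. Iterating the functional equation gives $1=Z_0\prod_{k\ge1}E(y^k)$, which is the assertion. ∎

**Proposition 6.2.** *If $\sigma\in R$ is isotropic and $m\ge2$, there is no stable module of dimension $m\sigma$.*

*Proof.* Suppose there is one, and put $\alpha=m\sigma$. Make $\theta$ generic and replace $\sigma$ by the positive generator of $L\cap\mathbb Q\alpha$, adjusting $m\geq 2$. The elements of $L$ between $0$ and $\alpha$ are now $0,\sigma,\dots,m\sigma$. By Lemma 5.1 we may assume $K=\overline{\mathbb F}$. Let $\mathbb F_u$ run over the finite extensions of $\mathbb F$.

Let $a_j(u)$ be the number of isomorphism classes of stable modules over $K$ of dimension $j\sigma$ that are fixed by the Frobenius of $\mathbb F_u$. By Lang's theorem,
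$$a_j(u)=(u-1)\,|\mathrm{Rep}^s(j\sigma)(\mathbb F_u)|\big/|G_{j\sigma}(\mathbb F_u)|.$$
By Galois descent, the simple objects of $\mathcal A$ over $\mathbb F_u$ correspond to Frobenius orbits of stable modules over $K$. An orbit of size $d$ in dimension $j\sigma$ gives a simple object of dimension $dj\sigma$ with endomorphism field $\mathbb F_{u^d}$.

By (F1), there are no extensions between distinct simple objects with dimensions in $\mathbb N\sigma$. So in dimensions at most $\alpha$, the left side of Theorem 3.1 is the product, over these simple objects, of the series of Lemma 6.1. Also $a_j(u^n)$ is the sum of the sizes of the orbits in dimension $j\sigma$ whose size divides $n$. Taking logarithms, with $y=x^\sigma$, we get
$$\sum_{j,k,n\ge1}\frac{a_j(u^n)}{n(u^n-1)}\,y^{jkn}\equiv\sum_{l,n\ge1}\frac{B_{l\sigma}(u^n)}n\,y^{ln}\pmod{y^{m+1}} .$$

This holds for all $u$. Induction on $l$ and Proposition 4.1 give
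$$\sum_{j\mid l}a_j(u)=(u-1)B_{l\sigma}(u)=u^2+O(u)\qquad(1\le l\le m).$$
Comparing $l=1$ with $l=m$ shows that $a_m(u)=O(u)$.

But $\mathrm{Rep}^s(\alpha)$ has dimension $\dim G_\alpha+1$ by (F3). By Lang–Weil, $a_m(u)\ge u^2/2$ for infinitely many $u$. This is a contradiction. ∎

## 7. Existence of stable modules

From now on we work over $K$. For constructible sets $Y\subseteq\mathrm{Rep}(\alpha)$ and $Z\subseteq\mathrm{Rep}(\alpha')\times\mathrm{Rep}(\alpha'')$, put
$$\nu(Y)=\dim Y-e(\alpha),\qquad\nu(Z)=\dim Z-e(\alpha')-e(\alpha'').$$
Thus $\nu(\mathrm{Rep}^{ss}(\alpha))=P(\alpha)$ and $\nu(\mathrm{Rep}^s(\alpha))=p(\alpha)$ when these sets are non-empty. If $S$ is stable of dimension $\beta$, the orbit of $S^m$ has $\nu=-m^2p(\beta)$. All sets used below are constructible by Chevalley's theorem.

**Lemma 7.1.** *Let $Z$ as above be closed under isomorphism, with $\dim\mathrm{Hom}(X',X'')=h$ for all $(X',X'')\in Z$. Put $\alpha=\alpha'+\alpha''$. The set of pairs $(X,U)$, with $X\in\mathrm{Rep}(\alpha)$ and $U$ a submodule such that $(U,X/U)\in Z$, has dimension*
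$$e(\alpha)+\nu(Z)+h.$$
*If $\mathrm{Ext}^1(X'',X')\neq0$ throughout $Z$, the subset of non-split pairs has the same dimension.*

*Proof.* The graded subspace $U$ varies in a product of Grassmannians of dimension $\alpha'\cdot\alpha''$. Given $U$ and $(X',X'')$, the off-diagonal blocks form a vector space $V$, with an exact sequence
$$0\to\mathrm{Hom}(X'',X')\to\bigoplus_i\mathrm{Hom}_K(X''_i,X'_i)\to V\to\mathrm{Ext}^1(X'',X')\to0 .$$
By (F1), $\dim V=\alpha'\cdot\alpha''+h-(\alpha',\alpha'')$. Now use
$$2\,\alpha'\cdot\alpha''-(\alpha',\alpha'')=e(\alpha)-e(\alpha')-e(\alpha'').$$
If $\mathrm{Ext}^1\ne0$, the split extensions form a proper subspace of $V$. ∎

The next argument is a variant of the dimension estimates in [CB03] and [CS].

**Proposition 7.2.** *If $\alpha\in\Sigma$, then $\mathrm{Rep}^{ss}(\alpha)$ is irreducible and contains a stable module.*

*Proof.* Here $P(\alpha)=p(\alpha)$ and $c(\alpha)=1$. So $\mathrm{Rep}^{ss}(\alpha)$ is irreducible, by Theorem A(1) and (F3). We show that the non-stable locus has $\nu<p(\alpha)$.

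Fix a stable module $S$ of dimension $\beta$. By Corollary 5.2, $\beta\in R$. Call an object of $\mathcal A$ *$S$-isotypic* if all its composition factors are $S$. Consider those with socle layers $S^{m_1},\dots,S^{m_l}$ in $\mathcal A$. They satisfy $\dim\mathrm{Hom}(\operatorname{soc}X,X/\operatorname{soc}X)=m_1m_2$. By Lemma 7.1 and induction, they form a set with
$$\nu\le-p(\beta)\sum_j m_j^2+\sum_j m_jm_{j+1}\le-p(\beta).$$
If $p(\beta)\ge1$, the second inequality holds because $\sum m_j^2-\sum m_jm_{j+1}\ge1$. If $p(\beta)=0$, it holds because $\mathrm{Ext}^1(S,S)=0$, so that $l=1$.

Now let $S$ vary. The orbits in $\mathrm{Rep}^s(\beta)$ have codimension $2p(\beta)$. So, for fixed $k$, the modules of dimension $k\beta$ which are $S$-isotypic for some $S\in\mathrm{Rep}^s(\beta)$ form a set with $\nu\le p(\beta)$.

A non-stable $X\in\mathrm{Rep}^{ss}(\alpha)$ has a stable submodule $S$ of some dimension $\beta<\alpha$. Let $U$ be its largest $S$-isotypic subobject, of dimension $k\beta$. Then $\mathrm{Hom}(U,X/U)=0$. By Lemma 7.1, the modules $X$ with given $\beta$ and $k$ form a set with
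$$\nu\le p(\beta)+P(\alpha-k\beta)\le kp(\beta)+P(\alpha-k\beta)<p(\alpha),$$
where $P(0)=0$. The last inequality holds because $\alpha\in\Sigma$. There are only finitely many pairs $(\beta,k)$. ∎

Applying (F1) to stable modules, we deduce that for $\beta,\beta'\in\Sigma$,
$$(\beta,\beta')\le0\quad\text{unless $\beta=\beta'$ is a real root.} \tag{7.1}$$

## 8. Non-existence of stable modules

A *$\Sigma$-decomposition* is a decomposition with all parts in $\Sigma$. Call it *fine* if it is also maximal. A part outside $\Sigma$ can be split without decreasing $\sum p$. So every decomposition can be refined to a $\Sigma$-decomposition, and every maximal decomposition to a fine one.

**Proposition 8.1.** *Let $\alpha\in R\setminus\Sigma$ satisfy $(\alpha,\beta)\le0$ for all $\beta\in\Sigma$. Suppose that $\alpha$ is not of the form $m\sigma$ with $m\ge2$ and $\sigma\in R$ isotropic. Then:*

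1. *$P(\alpha)=p(\alpha)$.*
2. *There is a unique fine decomposition $\alpha=\beta_1+\dots+\beta_r$, and $r\ge2$.*
3. *Every semistable module of dimension $\alpha$ has a filtration in $\mathcal A$ whose subquotients have dimensions $\beta_1,\dots,\beta_r$, in some order.*

*Proof.* Let $\tau=(\beta_1,\dots,\beta_r)$ be any fine decomposition. Then $r\ge2$, because $\alpha\notin\Sigma$.

**Step 1: $\tau$ defines a forest.** For non-empty $J\subseteq\{1,\dots,r\}$, put
$$\beta_J=\sum_{j\in J}\beta_j,\qquad \deg_J(j)=-\sum_{k\in J\setminus\{j\}}(\beta_j,\beta_k).$$
Maximality gives $P(\beta_J)=\sum_{j\in J}p(\beta_j)$. By (5.1),
$$\kappa(J):=\tfrac12\sum_{j\in J}\big(2-\deg_J(j)\big)=1+\sum_{j\in J}p(\beta_j)-p(\beta_J)\ge1. \tag{8.1}$$

Call $j$ *repeated* if $\beta_j$ is real and equals $\beta_k$ for some $k\ne j$. Call $J$ *admissible* if it contains all repeated indices and $\deg_J(j)\ge2$ for each of them. If $\beta_j$ is real, the hypothesis $(\alpha,\beta_j)\le0$ says that $j$ has degree at least $2$ in the full index set. So the full index set is admissible.

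Let $J\neq\emptyset$ be admissible. By (8.1), some $j\in J$ has $\deg_J(j)\le1$, and this $j$ is not repeated. By (7.1), the numbers $(\beta_j,\beta_k)$ for $k\in J\setminus\{j\}$ all vanish, except possibly for one which equals $-1$. That exceptional $k$ is not repeated, since otherwise the value $-1$ would occur twice. Hence $J\setminus\{j\}$ is admissible.

We can continue in this way until $J$ is empty. It follows that no index is repeated, and that $(\beta_j,\beta_k)\in\{0,-1\}$ for $j\ne k$. It also follows that the graph $\Gamma_\tau$, which joins $j$ and $k$ when $(\beta_j,\beta_k)=-1$, is a forest. Consequently $\kappa(J)$ is the number of components of the subgraph induced on $J$.

**Step 2: $\Gamma_\tau$ is a tree.** Let $C=\{\gamma: w\gamma\in\mathbb N^I\text{ for all }w\in W\}$. This set is $W$-stable, is closed under addition, and contains the positive imaginary roots.

Each component of $\Gamma_\tau$ has a vertex of degree at most $1$, and its root must be imaginary. Start there and add adjacent vertices one at a time. The partial sum $\gamma$ stays in $C$. Indeed, the next root $\beta_j$ is either imaginary, or it is real and $\gamma+\beta_j$ is the reflection of $\gamma$ in $\beta_j$.

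Suppose $\Gamma_\tau$ is disconnected. Then $\alpha=\gamma+\gamma'$ with non-zero $\gamma,\gamma'\in C\cap L$ and $(\gamma,\gamma')=0$. The root $\alpha$ lies in $C$, so it is imaginary, and $w\alpha\in\mathcal F$ for some $w\in W$. Lemma 2.1, applied to $w\alpha=w\gamma+w\gamma'$, shows that $\alpha$ is isotropic and $\gamma$ is proportional to $\alpha$. Then $\alpha$ has the excluded form.

So $\Gamma_\tau$ is a tree. Now (8.1) for the full index set gives $P(\alpha)=p(\alpha)$, which is (1).

**Step 3: an upper bound for $c(\alpha)$.** Let $A_\tau$ be the group of permutations of the indices which preserve $j\mapsto\beta_j$. It acts on $\Gamma_\tau$. Adjacent vertices carry different roots, since $(\beta,\beta)$ is even. So a total order on $\Sigma$ gives an $A_\tau$-invariant orientation of $\Gamma_\tau$. Hence $A_\tau$ has the same number $n_\tau$ of orbits on orientations as on sets of edges.

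Every maximal decomposition is obtained from some fine $\tau$ by summing over the blocks $J$ of a partition of the indices, with $p(\beta_J)=\sum_{j\in J}p(\beta_j)$ for each block. By (8.1) each block is connected. So the decomposition is determined by $\tau$ and the $A_\tau$-orbit of the set of edges inside the blocks.

The trivial decomposition is maximal, and it arises from the full edge set of every $\tau$. If there are $f$ fine decompositions, we therefore have
$$c(\alpha)\le\sum_\tau n_\tau-(f-1). \tag{8.2}$$

**Step 4: families of non-stable modules.** Fix $\tau$ and an orientation $o$ of $\Gamma_\tau$. For a subtree $J$, let $\mathcal Y_J\subseteq\mathrm{Rep}^{ss}(\beta_J)$ be the set of modules $Y$ whose composition factors in $\mathcal A$ are pairwise non-isomorphic and can be labelled $S_j$ $(j\in J)$ so that:

* $\underline\dim S_j=\beta_j$;
* for each arrow $j\to k$ of $o$ inside $J$, every subobject of $Y$ having $S_j$ as a factor also has $S_k$ as a factor.

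We claim that $\nu(\mathcal Y_J)\ge\sum_{j\in J}p(\beta_j)$. For a single vertex this follows from Proposition 7.2.

Otherwise let $j$ be a leaf of $J$, with neighbour $k$. Let $Z$ be the set of pairs consisting of $Y'\in\mathcal Y_{J\setminus\{j\}}$ and $S\in\mathrm{Rep}^s(\beta_j)$, with $S$ not a factor of $Y'$. If $\beta_j$ is real, the last condition is automatic, as no index is repeated. If $\beta_j$ is imaginary, it excludes finitely many orbits of positive codimension for each $Y'$. Hence $\nu(Z)=\nu(\mathcal Y_{J\setminus\{j\}})+p(\beta_j)$.

There are no non-zero maps between $S$ and $Y'$ in either direction. By (F1), both $\mathrm{Ext}^1$ groups between them are one-dimensional. Also $S$ has no extensions in either direction with the factors $S_l$ of $Y'$ for $l\ne k$.

* If $j\to k$, take a non-split extension $0\to Y'\to Y\to S\to0$. Suppose a subobject $V\subseteq Y$ has $S$ but not $S_k$ as a factor. Then $\mathrm{Ext}^1(S,V\cap Y')=0$, so the surjection $V\to S$ splits. This splits the extension, a contradiction.
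* If $k\to j$, take a non-split extension $0\to S\to Y\to Y'\to0$. Suppose $V\subseteq Y$ has $S_k$ but not $S$ as a factor. Then $S$ embeds in $Y/V$, and the quotient has neither $S$ nor $S_k$ as a factor. So this embedding splits, again a contradiction.

The conditions for the other arrows are inherited from $Y'$. So $Y\in\mathcal Y_J$ in both cases. Since $Y$ is multiplicity-free, it has only finitely many subobjects in $\mathcal A$. Lemma 7.1 now gives $\nu(\mathcal Y_J)\ge\nu(Z)$, proving the claim.

**Step 5: comparison.** Write $\mathcal Y(\tau,o)$ for the set attached to the whole tree. A module in it determines $\tau$. It also determines $o$ up to $A_\tau$. Indeed, the conditions for $j\to k$ and $k\to j$ cannot both hold, because some term of a composition series has exactly one of $S_j,S_k$ as a factor.

We have therefore found $\sum_\tau n_\tau$ pairwise disjoint constructible subsets of $\mathrm{Rep}^{ss}(\alpha)$, each of the top dimension $e(\alpha)+P(\alpha)$. Each contains a dense open subset of some top-dimensional component, and these components are distinct. By Theorem A(1), $\sum_\tau n_\tau\le c(\alpha)$. With (8.2) this gives $f=1$ and $n_\tau=c(\alpha)$, proving (2).

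By (1) and (F3), all components of $\mathrm{Rep}^{ss}(\alpha)$ are top-dimensional. So the union of the sets $\mathcal Y(\tau,o)$ is dense. Having a filtration with prescribed dimension vectors is a closed condition. The terms of the resulting filtrations have $\theta$-value zero, so they lie in $\mathcal A$. This proves (3). ∎

*Proof of Theorem A(2).* One direction, and the irreducibility, is Proposition 7.2. Conversely, suppose $X$ is stable of dimension $\alpha\notin\Sigma$. Then $\alpha\in R$ by Corollary 5.2. For $\beta\in\Sigma$, applying (F1) to $X$ and a stable module of dimension $\beta$ gives $(\alpha,\beta)\le0$. By Proposition 6.2, $\alpha$ does not have the form excluded in Proposition 8.1. So Proposition 8.1(3) contradicts the stability of $X$. ∎

## 9. Irreducibility

The additive analogue of the next result is the main theorem of [CB02], whose reduction to the fundamental region we follow. A weaker multiplicative decomposition is given in [ST].

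**Proposition 9.1.** *If $\alpha$ has a decomposition, then it has a $\Sigma$-decomposition of which every $\Sigma$-decomposition of $\alpha$ is a refinement.*

*Proof.* We use induction on $\sum_i\alpha_i$, for all $(q,\theta)$ at once. We may assume $\alpha\notin\Sigma$.

Suppose $(\alpha,\epsilon_i)>0$ for some $i$. If $\epsilon_i\in L$, then $\epsilon_i\in\Sigma$, and by (7.1) it occurs in every $\Sigma$-decomposition. We then apply induction to $\alpha-\epsilon_i$. If $\epsilon_i\notin L$, then $s_i$ maps $R$ bijectively onto the set of positive roots in $s_iL$, preserving $p$. The group $s_iL$ is attached to the reflected parameters, so we apply induction to $s_i\alpha$.

If $\alpha$ has disconnected support, we treat its components separately. So we may assume $\alpha\in\mathcal F$. Then $\alpha\in R$, and $(\alpha,\beta)\le0$ for all $\beta\in\mathbb N^I$.

Suppose Proposition 8.1 applies. Given a $\Sigma$-decomposition, form a direct sum of stable modules of the corresponding dimensions. By Proposition 8.1(3) and the Jordan–Hölder theorem, the decomposition refines the fine one.

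Otherwise $\alpha$ is isotropic, and we may assume that $Q$ is affine. Write $\alpha=m\sigma$, where $\sigma$ is the positive generator of $L\cap\mathbb Z\delta$. Then $\sigma\in\Sigma$, because the parts of any non-trivial decomposition of $\sigma$ are real. We claim that every $\Sigma$-decomposition $D$ of $m\sigma$ refines $\sigma+\dots+\sigma$. By induction on $m$, it suffices to find parts of $D$ with sum $\sigma$.

Let $\rho$ be a part of $D$; we may assume $\rho\neq\sigma$. Since $T(\sigma-\rho)=T(\rho)\le1$, the vector $\sigma-\rho\in L$ is a root. It is positive, since otherwise $\rho=\sigma+(\rho-\sigma)$ would contradict $\rho\in\Sigma$. So $\sigma$ has a $\Sigma$-decomposition $D'$ containing $\rho$.

Cancel the common parts of $D$ and $D'$, with multiplicity. Let $\gamma$ and $\gamma'$ be the sums of the remaining parts. Then $(\gamma,\gamma')\le0$ by (7.1). Since $\gamma-\gamma'=(m-1)\sigma$ is radical, $(\gamma',\gamma')\le0$. So $\gamma'\in L\cap\mathbb N\delta=\mathbb N\sigma$. As $\gamma'<\sigma$, we get $\gamma'=0$. Thus $D'$ is contained in $D$. ∎

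*Proof of Theorem A(3).* Let $\alpha=\sum_j\sigma_j$ be the decomposition of Proposition 9.1. A fine decomposition refines it, and any proper refinement has smaller $\sum p$. Hence $\sum_j p(\sigma_j)=P(\alpha)$.

The direct sum morphism $\prod_j\mathcal M(\sigma_j)\to\mathcal M(\alpha)$ has finite fibres. It is surjective by Theorem A(2) and Proposition 9.1. By Proposition 7.2 and (F3), each $\mathcal M(\sigma_j)$ is irreducible of dimension $2p(\sigma_j)$. The result follows. ∎

## 10. Applications

### 10.1 Proof of Theorem B

Take $\theta=0$. As in [CH18], form $Q_\infty$ by adding a vertex $\infty$ and an arrow $b:\infty\to v$. Put $b,b^*$ last in the order, and set $q_\infty=1$.

Let $X$ be a nearly representation. Put $X_\infty=K$ and write $q_v\Phi_v(X)^{-1}=1+X_bX_{b^*}$. Taking determinants gives $1+X_{b^*}X_b=q^{\underline\dim X}=1$. So $X$ extends to a $\Lambda^q(Q_\infty)$-module.

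Conversely, a $\Lambda^q(Q_\infty)$-module of dimension $\alpha=\epsilon_\infty+m\delta$ restricts to a nearly representation $X$. If the module is simple, so is $X$. Indeed, a subrepresentation $U\subseteq X$ is preserved by $X_bX_{b^*}=q_v\Phi_v(X)^{-1}-1$, so it extends to a submodule with $U_\infty=X_{b^*}(U_v)$.

We have $p(\alpha)=m\delta_v$, and $\alpha\in\mathcal F$ whenever $m\delta_v\ge2$.

(1) Here $\epsilon_\infty,\delta\in\Sigma$. The decomposition $\alpha=\epsilon_\infty+\delta+\dots+\delta$ has $\sum p=m=p(\alpha)$, so $\alpha\notin\Sigma$. Since $\alpha\in\mathcal F$ is indivisible, Proposition 8.1 applies, and this decomposition is the fine one. Restrict the filtration of Proposition 8.1(3) to $\bar Q$.

(2) Let $h$ be the order of $q^\delta$, so that $h\mid m$. If $h\delta_v=1$, then $m=1$ and $\delta\in\Sigma$. So there is a simple $\Lambda^q(Q)$-module of dimension $\delta$.

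Suppose $h\delta_v\ge2$. Then $\alpha\in\mathcal F$. In a non-trivial decomposition of $\alpha$, let $\gamma\neq0$ be the sum of the parts supported on $Q$, and let $k$ be the number of these parts that are imaginary. The remaining part has $p(\alpha-\gamma)=m\delta_v-\gamma_v-T(\gamma)$. So
$$p(\alpha)-\sum_j p(\beta_j)=\gamma_v+T(\gamma)-k .$$
If $k\ge1$, this is positive because $\gamma_v\ge kh\delta_v>k$. If $k=0$, it is positive because either $T(\gamma)>0$ or $\gamma$ is a positive multiple of $\delta$. Hence $\alpha\in\Sigma$, and Theorem A(2) gives a simple module. ∎

In case (1) the tree is a star with $m$ leaves, so $\mathrm{Rep}(\alpha)$ has exactly $m+1$ components. This is a multiplicative analogue of Gan and Ginzburg's description of the almost-commuting variety [GG].

### 10.2 Theorem B implies the main theorem of [CH18]

Let $\delta_v=1$, $\lambda\cdot\delta=0$ and $m>1$. Suppose $\Pi^\lambda Q$ has a simple nearly representation of dimension $m\delta$. By [CH18, Lemma 3.3], it gives a simple module $X$, either for $\Pi^\lambda Q$ in dimension $m\delta$ or for $\Pi^\lambda Q_\infty$ in dimension $\epsilon_\infty+m\delta$.

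Let $\mu$ be the additive moment map, so that $\mu(X)=\lambda$. Under the trace pairing, the annihilator of the image of $d\mu_X$ is $\mathrm{End}(X)=K$. So this image consists of all tuples with total trace zero.

In $K[[t]]$, put $q_i=1+t\lambda_i$ for $i\ne v$, and define $q_v$ by $q^\delta=1$. Then $q_v\equiv1+t\lambda_v\pmod{t^2}$. Let $\Phi^t_i$ be defined like $\Phi_i$, but with factors $(1+tX_aX_{a^*})^{\pm1}$. Then $\Phi_i^t(X)\equiv q_i\pmod{t^2}$.

Suppose a lift $\tilde X$ of $X$ satisfies $\Phi^t_i(\tilde X)\equiv q_i+t^{n+1}c_i\pmod{t^{n+2}}$, with $n\ge1$. Taking determinants gives $\sum_i\operatorname{tr}c_i=0$. Choose $Y$ with $d\mu_X(Y)=-(c_i)_i$. Then $\tilde X+t^nY$ solves the equations modulo $t^{n+2}$.

In the limit we obtain an exact solution over $K[[t]]$. By Burnside's theorem and Nakayama's lemma, it is a simple representation over $\overline{K((t))}$. Multiplying the starred arrows by $t$ makes it a simple $\Lambda^q$-module. By §10.1, this gives a simple nearly representation of dimension $m\delta$, contradicting Theorem B(1). ∎

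### 10.3 The Deligne–Simpson problem in every characteristic

Let $C_1,\dots,C_k$ be conjugacy classes in $\mathrm{GL}_n(K)$. Choose $\xi_{i1},\dots,\xi_{iw_i}\in K^*$ with $\prod_j(A-\xi_{ij})=0$ for $A\in C_i$. Let $Q$ be the star-shaped quiver with arrows $a_{ij}:[i,j]\to[i,j-1]$ for $1\le j<w_i$, where every $[i,0]$ is the central vertex $0$. Put
$$\alpha_0=n,\qquad\alpha_{ij}=\operatorname{rank}\prod_{l\le j}(A-\xi_{il})\ \ (A\in C_i),\qquad q_0=\prod_i\xi_{i1}^{-1},\qquad q_{ij}=\frac{\xi_{ij}}{\xi_{i,j+1}}.$$

**Corollary C.** *Over any algebraically closed field, the equation $A_1\cdots A_k=1$ has an irreducible solution with $A_i\in C_i$ if and only if $\alpha\in\Sigma_{q,0}$.*

*Proof.* By Theorem A(2), it suffices to check that the dictionary of [CS, Lemma 8.3] holds over $K$. We write $a_{ij}$ also for the corresponding linear map.

Given an irreducible solution, let $X_{ij}$ be the image of $\prod_{l\le j}(A_i-\xi_{il})$. Let $a_{ij}$ be the inclusion, and let $a_{ij}^*=\xi_{ij}^{-1}A_i-1$. This is a $\Lambda^q$-module of dimension $\alpha$. A submodule is zero or everything at the central vertex. Since the $a_{ij}$ are injective and the $a^*_{ij}$ are surjective, the module is simple.

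Conversely, let $X$ be simple of dimension $\alpha$. Put $A_i=\xi_{i1}(1+a_{i1}a_{i1}^*)$, so that $A_1\cdots A_k=1$. Let $A_i$ act on $X_{ij}$ by $\xi_{ij}(1+a_{ij}^*a_{ij})$. By the relations, $A_i$ commutes with all maps along the $i$th leg, acts as $\xi_{iw_i}$ at the end of the leg, and satisfies $a_{ij}a_{ij}^*=\xi_{ij}^{-1}A_i-1$.

If $U\subseteq X_0$ is invariant under all $A_i$, the spaces $a_{ij}^*\cdots a_{i1}^*U$ form a submodule. So the solution is irreducible and the $a_{ij}^*$ are surjective. The kernels of the maps $a_{i1}\cdots a_{ij}$ also form a submodule, which is zero at the central vertex. So the $a_{ij}$ are injective.

On $X_0$, the product $\prod_{l\le j}(A_i-\xi_{il})$ is a non-zero multiple of $a_{i1}\cdots a_{ij}a_{ij}^*\cdots a_{i1}^*$ for $j<w_i$. It therefore has rank $\alpha_{ij}$, and it vanishes for $j=w_i$. These ranks determine the conjugacy class, so $A_i\in C_i$. ∎
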